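# Murphy's law for surface singularities and the limits of the Kollár–Shepherd-Barron correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every singularity of a variety over $\mathbb Q$ occurs, up to smooth factors, as a union of smoothing components of a rational surface singularity. We construct a smoothing component of a rational surface singularity in which no smoothing has finitely generated canonical algebra. We also prove that deformation spaces of normal Gorenstein surface singularities satisfy Murphy's law scheme-theoretically, in every characteristic. This answers a question of Vakil.

## 1. Introduction

Let $\operatorname{Def}(X)$ be the base of the semiuniversal deformation of a normal surface singularity $X$. A *component* is an irreducible component with its reduced structure. Two germs have the same *type* if they become isomorphic after multiplication by smooth germs. We work over $\mathbb C$, except in Theorem C.

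### Previous results

For quotient singularities, Kollár and Shepherd-Barron [KSB] matched the components of $\operatorname{Def}(X)$ with P-resolutions. In the cyclic case the components are smooth (see [BC]), and Tevelev and Urzúa [TU] attach a quiver to each of them. A basic problem is how much of this picture survives for rational singularities. Singular components already occur for rational quadruple points [JS1], and line arrangements give many components of sandwiched singularities [JS3].

Kollár [K, Conjecture 6.2.1] conjectured that the *canonical algebra* $\bigoplus_{m\ge0}\omega_{\mathcal V}^{[m]}$ is finitely generated for every one-parameter smoothing $\mathcal V$ of a rational surface singularity. Components would then be described by $\mathbb Q$-Gorenstein deformations of *P-modifications*, which are certain modifications of $X$ with relatively ample canonical class; see [PS1].

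The strongest results on this conjecture are due to Park and Shin [PS2]. They prove it when the negative of the self-intersection exceeds the valency by at least three at every node of the resolution graph. They disprove it for two homogeneous smoothings. They also show that finite generation can vary with the smoothing inside one component. These statements leave open whether every component contains at least some smoothings that come from P-modifications.

Vakil [V] proved that every singularity type over $\mathbb Z$ occurs as the deformation space of an isolated threefold singularity. He asked in [V, §2]: "Do deformations of surface singularities (say isolated and Cohen-Macaulay) satisfy Murphy's Law?"

### New results

**Theorem A.** *Let $V$ be an integral scheme of finite type over $\mathbb Q$ and let $v\in V(\mathbb C)$. There is a rational surface singularity $X$ such that a union of smoothing components of $\operatorname{Def}(X)$ has the type of $(V,v)$. In particular, each analytic branch of $(V,v)$ has the type of a single smoothing component. One can choose $X$ with reduced fundamental cycle and star-shaped resolution graph.*

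Thus even the normalizations of smoothing components can be arbitrarily singular. For example, they need not be Cohen–Macaulay.

**Theorem B.** *There is a rational surface singularity $X$ of multiplicity $15$ with a smoothing component $\mathcal C$ such that no one-parameter smoothing in $\mathcal C$ has finitely generated canonical algebra. Hence no smoothing in $\mathcal C$ is the blow-down of a $\mathbb Q$-Gorenstein smoothing of a P-modification. The component $\mathcal C$ is smooth.*

The deformation space of a rational singularity is generically smooth, so it cannot have an arbitrary scheme structure. Without rationality we obtain the full statement.

**Theorem C.** *Let $k$ be algebraically closed. Put $W=k$ in characteristic zero, and let $W$ be the Witt ring of $k$ otherwise. Let $Y$ be of finite type over $\mathbb Z$ and let $y\in Y(k)$. There is a normal Gorenstein surface singularity over $k$ whose versal deformation ring over $W$ has the type of $\widehat{\mathcal O}_{Y_W,y}$. That is, the two $W$-algebras become isomorphic after adjoining power series variables.*

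For example, for every prime $p$ and every $r\ge1$, some Gorenstein surface singularity over $\overline{\mathbb F}_p$ lifts modulo $p^r$ but not modulo $p^{r+1}$.

### Tools

We use the following form of Mnëv's theorem. An *incidence scheme* parametrizes distinct labelled points and distinct labelled lines in $\mathbb P^2_{\mathbb Z}$ with prescribed incidences and non-incidences. The first four points are the standard frame, each line contains at least three of the points, and any two lines meet in one of the points.

**Universality theorem** (Mnëv, Sturmfels; Lee–Vakil [LV, main theorem and §2.1]). *Every point of a scheme $Y$ of finite type over $\mathbb Z$ lies in the image of a smooth morphism from an incidence scheme to $Y$.*

Sections 2 and 3 build on the equations and picture deformations of de Jong and van Straten [JS2, JS3]; we prove the version we need. The main new point is Proposition 3.1, which realizes deformations to the normal cone as unions of smoothing components.

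Theorem B uses Zariski's idea of a non-torsion line bundle on a cubic [Z]. A root-of-unity condition also appears in [PS2]. Theorem C uses complete intersection curves, as in [FP] and [V], and Wahl's relation between Gaussian maps and deformations of cones [W].

## 2. A versal family

Fix $n\ge2$ distinct polynomials $f_1^0,\dots,f_n^0\in\mathbb C[x]$ vanishing at $0$. Fix integers $l_i$ and $N$ with
$$l_i>\operatorname{ord}_0(f_i^0-f_j^0)\quad(j\ne i),\qquad N\ge l_i,\ \deg f_i^0 .$$

Consider tuples $(f_i,g_i)$ of polynomials with $\deg f_i\le N$ and $g_i$ monic of degree $l_i$. Let $\mathcal P$ be the analytic germ at $(f_i^0,x^{l_i})$ defined by requiring $f_i-f_j$ to divide $g_j$ near $x=0$ for all $i\neq j$. Its equations are the coefficients of the Weierstrass remainders.

Put $h_{ij}=g_j/(f_i-f_j)$. Define a family $\mathcal X\to\mathcal P$ in the variables $x,y,z_1,\dots,z_n$ by
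$$z_i(y-f_i)=g_i,\qquad z_iz_j=h_{ij}z_i+h_{ji}z_j\quad(i\ne j).\tag{1}$$
The second group of equations, multiplied by $f_i-f_j$, follows from the first.

**Proposition 2.1.** *The space $\mathcal X$ is flat over $\mathcal P\times\mathbb C_x$. The central fibre $X$ of $\mathcal X\to\mathcal P$ is a rational singularity of multiplicity $n+1$ with reduced fundamental cycle. Its resolution graph is star-shaped if the $f_i^0$ have distinct linear terms. The map $\mathcal P\to\operatorname{Def}(X)$ is smooth.*

*Proof.* **Flatness.** The elements $f_i-f_j$ are non-zero-divisors in $\Lambda=\mathcal O_{\mathcal P}\{x\}$. Clearing denominators gives
$$h_{ij}g_i+h_{ji}g_j=0,\qquad h_{ij}h_{ki}+h_{ji}h_{kj}=h_{ki}h_{kj}.$$
Regard (1) as rules for rewriting $yz_i$ and $z_iz_j$. By these identities, every way of rewriting $yz_iz_j$ gives $f_ih_{ij}z_i+f_jh_{ji}z_j$. Every way of rewriting $z_iz_jz_k$ gives $h_{ij}h_{ik}z_i+h_{ji}h_{jk}z_j+h_{ki}h_{kj}z_k$.

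So (1) is a monic Gröbner basis, and the quotient of $\Lambda[y,z]$ is free on $1$ and the positive powers of the individual variables. This proves flatness. The fibre over the origin of $\mathcal P\times\mathbb C_x$ is the union $\Gamma$ of the $n+1$ coordinate axes.

**The central fibre.** It follows that $X$ is Cohen–Macaulay and smooth along $\Gamma\setminus0$. Where $x\neq0$ it is the graph of the functions $x^{l_i}/(y-f_i^0)$. Hence $X$ is normal, and it is a germ of the blow-up of the ideal $\prod_i(y-f_i^0,x^{l_i})$. Thus it is a sandwiched singularity [JS3, §1], and in particular rational. Its embedding dimension is $n+2$, so its multiplicity is $n+1$.

To resolve $X$, blow up the first $l_i$ infinitely near points of each curve $y=f_i^0$. The exceptional set over the singular point consists of all the new curves except the last one on each branch. The function $x$ vanishes to order one on each of them, so the fundamental cycle is reduced. For transversal branches the graph has centre $-(n+1)$ and arms consisting of $l_i-2$ curves of self-intersection $-2$.

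**Versality.** Let $A'\to A$ be a small extension of Artin algebras with kernel $J$. Take a formal deformation of $X$ over $A'$ whose restriction to $A$ is presented by (1), for a point of $\mathcal P(A)$. We must lift this presentation.

Lift $x$. The deformation becomes a flat deformation of $\Gamma$ over $\Lambda'=A'[[x]]$. We first lift (1) allowing arbitrary coefficients in $\mathfrak m_{\Lambda'}$ that satisfy $g_j=(f_i-f_j)h_{ij}$. We pass through the rings $\Lambda'/x^rJ\Lambda'$ and take the limit. So it suffices to lift across a surjection $\Lambda_1\to\Lambda_0$ whose kernel $K$ is killed by $\mathfrak m_{\Lambda_1}$.

Put $z_0=y$ and lift $z_0,\dots,z_n$ arbitrarily. By flatness and completeness, each function is uniquely an element of $\Lambda_1\oplus\bigoplus_k z_k\Lambda_1[[z_k]]$. We have
$$z_iz_j=(\text{affine-linear in }z_i,z_j)+\sum_kz_k\varphi_{ij}^k(z_k),\qquad \varphi_{ij}^k\in K\otimes\mathbb C[[z_k]],$$
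where the affine-linear part has coefficients in $\mathfrak m_{\Lambda_1}$.

For distinct $i,j,k$, the nonlinear part of $(z_iz_j)z_k$ is $z_k^2\varphi_{ij}^k(z_k)$, while that of $(z_jz_k)z_i$ is $z_i^2\varphi_{jk}^i(z_i)$. Hence $\varphi_{ij}^k=0$. Replacing each $z_j$ by $z_j-\sum_{i\ne j}\varphi_{ij}^i(z_i)$ makes every $z_iz_j$ affine-linear in $z_i,z_j$. Translating $z_i$ by an element of $K$ removes the term in $y$ from $yz_i$. The relations are now
$$yz_i=f_iz_i+g_i,\qquad z_iz_j=h_{ij}z_i+h_{ji}z_j+c_{ij}.$$
Comparing the coefficients of $y$ and $z_j$ in $(yz_i)z_j=y(z_iz_j)$ gives $c_{ij}=0$ and $g_i=(f_j-f_i)h_{ji}$. These relations generate the ideal, by flatness. This is the required lift.

It remains to make $f_i$ and $g_i$ polynomials. By Weierstrass preparation, rescaling $z_i$ by a unit congruent to $1$ modulo $J$ makes $g_i$ monic of degree $l_i$. Write $f_i=\tilde f_i+q_ig_i$ with $\deg\tilde f_i\le N$ and $q_i\in J[[x]]$. Then $\tilde z_i=z_i/(1+q_iz_i)$ satisfies $\tilde z_i(y-\tilde f_i)=g_i$.

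The difference $\tilde f_i-\tilde f_j$ is a unit times $f_i-f_j$, so $(\tilde f_i,g_i)\in\mathcal P(A')$. The remaining equations (1) follow by cancelling this non-zero-divisor. ∎

## 3. Components from point configurations

Let $U$ be a smooth germ and let $Y\subset U$ be defined by functions $\Delta_1,\dots,\Delta_r$. The *deformation to the normal cone* is
$$\mathcal D(Y,U)=\text{closure of }\{t\ne0,\ tc_j=\Delta_j\text{ for all }j\}\subset U\times\mathbb C_t\times\mathbb C^r .$$
Call a point of it *central* if it lies over the base point of $U$ and has $t=0$.

Let $\Sigma\subset\mathbb C^2$ be a finite set. Let $B_1,\dots,B_n\subset\Sigma$ be *blocks*, each consisting of two or three collinear points. Repeated blocks are allowed. We assume the following.

* **(H1)** Each point lies in two blocks spanning different lines. The points can be ordered $p_0,p_1,\dots$ so that $p_0,p_1$ share a block and, for $k\ge2$, two such blocks through $p_k$ each contain an earlier point.
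* **(H2)** Each block is disjoint from some other block.

Choose affine coordinates $(u,v)$ in which the points have distinct abscissae, $p_0=(0,0)$, and $p_1$ has abscissa $1$. Let $U$ be the smooth germ of nearby positions $(u_p,v_p)_{p\in\Sigma}$ with the same normalization.

For each distinct three-point block $B$, let $\Delta_B$ be the second divided difference of its points. This is a unit times their collinearity determinant. Let $Y_\Sigma\subset U$ be defined by the $\Delta_B$, and put $\mathcal D=\mathcal D(Y_\Sigma,U)$.

**Proposition 3.1.** *Let $d\in\mathcal D$ be central. There are data as in §2, a smooth germ $\mathbb A$, and a closed embedding*
$$\Phi:\mathcal G=(\mathcal D,d)\times\mathbb A\longrightarrow\mathcal P$$
*whose image is a union of smoothing components. The fibres over $t=0$ are singular.*

*Proof.* **The map.** The coordinates on $\mathbb A$ are $\xi,\eta$ and polynomials $\rho_i(x)$ of degree at most $N-|B_i|$. At the base point, $\xi=\eta=0$ and the $\rho_i$ are general constants. Put
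$$x_p=\xi+tu_p,\qquad y_p=\eta+tv_p,\qquad \pi_i=\prod_{p\in B_i}(x-x_p).$$
We call the points $(x_p,y_p)$ *marked*. Choose two points $p,q\in B_i$ and set
$$f_i=y_p+\frac{v_q-v_p}{u_q-u_p}(x-x_p)+c_{B_i}(x-x_p)(x-x_q)+\rho_i\pi_i,\tag{2}$$
omitting the term with $c_{B_i}$ if $|B_i|=2$.

For $t\ne0$, this is Newton's formula for all polynomials of degree at most $N$ whose graph contains the marked points of $B_i$. At the base point the $f_i^0$ are distinct and vanish at $0$. The linear coefficient of $f_i^0$ is the slope of $B_i$.

Let $\pi_{ij}=\prod_{p\in B_i\cap B_j}(x-x_p)$. It divides $f_i-f_j$ for $t\neq0$, and hence on all of $\mathcal G$. Write
$$f_i-f_j=(\text{unit})\cdot\pi_{ij}e_{ij}$$
with $e_{ij}$ a Weierstrass polynomial, and define
$$g_i=\pi_i\prod_{j\ne i}e_{ij},\qquad l_i=\deg g_i .\tag{3}$$

Up to a unit, $h_{ji}=(\pi_i/\pi_{ij})\prod_{k\ne i,j}e_{ik}$. This vanishes at $x=\xi$ when $t=0$. Indeed, if $B_i\not\subset B_j$, the first factor vanishes. Otherwise (H2) gives $k\ne i,j$ with $B_k\cap B_i=\emptyset$, and then $e_{ik}(\xi)=0$.

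Thus $l_i>\operatorname{ord}_0(f_i^0-f_j^0)$. The $l_i$ do not depend on $N$, so for large $N$ formulas (2) and (3) define $\Phi$. When $t=0$, the equations (1) have no constant or linear terms at $(\xi,\eta,0)$, so the fibre is singular there.

**Closed embedding.** We show that all coordinates on $\mathcal G$ are analytic functions of the coefficients of the $f_i$.

By (H1), each $x_p$ is the unique small root of some $f_i-f_j$ with nonzero linear term. This recovers the $x_p$, and hence $\xi,\eta,t$. Divided differences of a polynomial are polynomial in its coefficients and in the nodes. We therefore recover the $c_B$, the $\rho_i$, and the slopes $(v_q-v_p)/(u_q-u_p)$ for all $p,q$ in a common block.

One of these slopes is $v_{p_1}$. By (H1), each later point is the transversal intersection of two lines with known slopes through known points. This recovers all $(u_p,v_p)$.

**Good points.** Call $w\in\mathcal G$ *good* if $t\ne0$ and every $g_i$ has simple roots. For $t\neq0$, formula (3) shows that this amounts to three conditions on the curves $y=f_i$ near the origin:

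* they are pairwise transversal;
* the $i$-th curve contains only the marked points of $B_i$;
* no three of them meet at an unmarked point.

Adding a constant to $\rho_i$ moves the $i$-th curve in a pencil. Its base points are the marked points of $B_i$, and its tangents there vary. By Bertini's theorem the good points are dense in $\mathcal G$.

By flatness over the $x$-line, every fibre of $\mathcal X$ is the closure of the graph of the functions $g_i/(y-f_i)$. At a good point each ideal $(y-f_i,g_i)$ defines a reduced finite set. So the fibre is an open subset of the plane blown up at distinct points, and it is smooth. It avoids the strict transform of $y=f_i$, on which $z_i=\infty$.

**Openness.** Let $w$ be good and let $(f_i',g_i')\in\mathcal P$ be close to $\Phi(w)$. Each root $a$ of $g_i$ moves to a unique root $a_i'$ of $g_i'$. Each small zero $a$ of $f_i-f_j$ is simple and moves to a zero of $f_i'-f_j'$. By divisibility, that zero equals both $a_i'$ and $a_j'$.

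Hence, for each $p$, the curves $y=f_i'$ with $p\in B_i$ still have a common point near $(x_p,y_p)$, and $g_i'$ is still given by (3). Since $t\neq0$, these points and Newton's formula determine a point of $\mathcal G$ near $w$ mapping to $(f_i',g_i')$.

So $\Phi(\mathcal G)$ contains a neighbourhood in $\mathcal P$ of each point of a dense subset of $\Phi(\mathcal G)$. It is therefore a union of components. ∎

By Proposition 2.1, the corresponding union of components of $\operatorname{Def}(X)$ has the type of $(\mathcal D,d)$.

## 4. Proof of Theorem A

The smooth type is realized by the $A_1$ singularity, so assume that $V$ is singular at $v$.

**Lemma 4.1.** *The set of types of $\mathcal D(Y,U)$ at central points depends only on the type of the germ $Y$.*

*Proof.* Adding a redundant generator $\sum a_j\Delta_j$ replaces $\mathcal D$ by the graph of $\sum a_jc_j$. So the choice of generators is irrelevant.

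Replacing $(Y,U)$ by $(Y\times\mathbb C,U\times\mathbb C)$ or by $(Y\times0,U\times\mathbb C)$ multiplies $\mathcal D$ by $\mathbb C$. Finally, two embeddings of a germ into smooth germs of equal dimension are isomorphic. ∎

The next proof uses the substitution from Tougeron's implicit function theorem.

**Lemma 4.2.** *There is a closed subscheme $Y\subset\mathbb A^m_{\mathbb Q}$ with a complex point such that the associated space $\mathcal D(Y,\mathbb C^m)$ has the type of $(V,v)$ at a central point.*

*Proof.* We may assume $V\subset\mathbb A^m_{\mathbb Q}$ is closed of codimension $r$. By generic smoothness, we can choose polynomials $G=(G_1,\dots,G_r)$ in its ideal and a multiple $h$ of an $r\times r$ minor of $dG$ such that
$$V\cap\{h\ne0\}=\{G=0,\ h\ne0\}\ne\emptyset .$$
Since $v$ is singular, $h(v)=0$. Cramer's rule gives a polynomial $m\times r$ matrix $K$ with $dG\cdot K=h\cdot\mathrm{Id}$.

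For $b\in\mathbb C^r$ put $x'=x+h(x)^2K(x)b$. Taylor's formula gives
$$G(x')=G(x)+h^3(b+hQ),\qquad h(x')=h\,(1+hE).$$
Here $h=h(x)$, the entries of $Q$ lie in $(b)^2$, and $E\in(b)$. Set $a=(b+hQ)/(1+hE)^3$. Then
$$G(x')-h(x')^3a=G(x).$$

The map $(x,b)\mapsto(x',a)$ has identity differential at $(v,0)$ and preserves the locus $h=0$. It therefore identifies $V\times\mathbb C^r$ near $(v,0)$ with
$$V'=\text{closure of }\{G=h^3a,\ h\ne0\}.$$

Let $Y$ be defined by $h^3,G_1,\dots,G_r$, with base point $v$. On $\mathcal D(Y,\mathbb C^m)$ we have $tc_0=h^3$ and $tc_j=G_j$. The open set $c_0\ne0$ is $V'\times\mathbb C^*$, via $a_j=c_j/c_0$ and $t=h^3/c_0$. The point $x=v$, $a=0$, $c_0=1$ is central. ∎

**Lemma 4.3.** *Let $Y$ be of finite type over $\mathbb Q$, with a complex point. There is a configuration satisfying (H1) and (H2), whose blocks have pairwise distinct slopes, such that $Y_\Sigma$ has the type of $Y$.*

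*Proof.* Apply the universality theorem to a model of $Y$ over $\mathbb Z$. Freeing the frame multiplies the incidence scheme by $\mathrm{PGL}_3$. Each line is determined by two of its points. We obtain a finite subset of $\mathbb P^2$ and a list of collinear triples whose determinants define a germ of the required type.

We next arrange that different triples span different lines. Given a triple $p,q,r$, take a nondegenerate Desargues configuration having these points on its axis. It has seven further points $O,A,B,C,A',B',C'$. Replace the triple $pqr$ by the nine triples
$$ABp,\ BCq,\ CAr,\ OAA',\ OBB',\ OCC',\ A'B'p,\ B'C'q,\ C'A'r.$$

The first eight conditions define a germ that is smooth over the space of all nearby positions of $p,q,r$. Indeed, one chooses $O$, $A$, $B\in Ap$ and $A'\in OA$ freely, and then
$$C=Bq\cap Ar,\qquad B'=OB\cap A'p,\qquad C'=OC\cap B'q.$$
On this smooth germ, Desargues' theorem says that $r'=AC\cap A'C'$ lies on $pq$. The line $AC$ contains $r$ and is transversal to both $A'C'$ and $pq$. So $\det(C',A',r)$ and $\det(p,q,r)$ both generate the ideal of the locus $r=r'$. The replacement therefore preserves the type.

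Move the seven new points by a general projectivity fixing the axis pointwise. Then the new points and the nine lines differ from all those chosen earlier. Do this for each original triple.

Finally, add two general points $p_0,p_1$. Add the blocks $\{p_0,p_1\}$, $\{p_0,q\}$ and $\{p_1,q\}$ for every other point $q$. They impose no equations and ensure (H1) and (H2). For a general line at infinity, all slopes are distinct. ∎

*Proof of Theorem A.* Take $Y$ from Lemma 4.2 and $\Sigma$ from Lemma 4.3. By Lemma 4.1, $\mathcal D(Y_\Sigma,U)$ has the type of $(V,v)$ at a central point. Apply Propositions 3.1 and 2.1. The graph is star-shaped because the slopes are distinct. ∎

## 5. Proof of Theorem B

### The component

On the coordinate triangle of $\mathbb P^2$ put
$$\alpha_j=(0:1:-2^j),\qquad\beta_j=(-2^j:0:1),\qquad\gamma_j=(1:-2^j:0).$$
The points $\alpha_a,\beta_b,\gamma_c$ are collinear exactly when $a+b+c=0$. Let $\Sigma$ be the union of
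$$\{\alpha_0,\alpha_1,\alpha_3\},\qquad\{\beta_0,\beta_1,\beta_{-3}\},\qquad\{\gamma_0,\gamma_{-1},\gamma_{-2}\}.$$
Let $B_1,\dots,B_9$ be these three sets, each taken three times. Let $B_{10},\dots,B_{14}$ be
$$\alpha_0\beta_0\gamma_0,\quad\alpha_1\beta_0\gamma_{-1},\quad\alpha_0\beta_1\gamma_{-1},\quad\alpha_1\beta_1\gamma_{-2},\quad\alpha_3\beta_{-3}\gamma_0 .$$

Work in a general affine chart. The blocks span eight lines, each containing exactly three points of $\Sigma$. Condition (H2) is immediate, and (H1) holds for the order
$$\alpha_0,\ \alpha_1,\ \beta_0,\ \beta_1,\ \gamma_{-1},\ \gamma_0,\ \gamma_{-2},\ \alpha_3,\ \beta_{-3}.$$

The eight collinearity conditions have independent differentials. Indeed, the derivative of a condition with respect to one of its points is a nonzero conormal to its line. So in a linear relation, no point can lie on just one or two of the lines involved. The points $\alpha_3,\beta_{-3},\gamma_{-2}$ exclude five lines, and then $\gamma_0,\alpha_1,\beta_1$ exclude the other three. Independence persists on $U$, which is a slice for translations and homotheties.

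Thus $\mathcal D$ is smooth. Apply Proposition 3.1 at the central point $c=0$. We obtain a singularity $X$ of multiplicity $15$ and a smooth smoothing component $\mathcal C$ whose preimage in $\mathcal P$ is $\Phi(\mathcal G)$.

**Lemma 5.1.** *Let $S$ be the blow-up of $\mathbb P^2$ at $\Sigma$. A rational function on $S$ with poles only along the strict transforms of the eight lines is constant.*

*Proof.* Let $Z$ be the strict transform of the triangle. Then $Z^2=0$, and $Z$ has intersection number zero with each of the eight strict transforms.

Suppose $\chi$ is such a function and is not constant. For general $c$, the zero divisor $D$ of $\chi-c$ has no component in common with $Z$. It is linearly equivalent to the polar divisor, so $D\cdot Z=0$ and $D^2\ge0$. By the Hodge index theorem, $D\sim aZ$ for a positive integer $a$.

Since $D$ is disjoint from $Z$, its image is a plane curve of degree $3a$ cutting the triangle in $a\Sigma$. Let $G$ be its equation and let $G_i\ne0$ be the coefficient of $X_i^{3a}$. The products of the roots of $G(0,1,-\lambda)$, $G(-\lambda,0,1)$ and $G(1,-\lambda,0)$ are $G_1/G_2$, $G_2/G_0$ and $G_0/G_1$. Multiplying them gives $1=2^{a(4-2-3)}$, a contradiction. ∎

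### An arbitrary smoothing in the component

Let $\mathcal V\to(\mathbb C_s,0)$ be a smoothing in $\mathcal C$. Its classifying arc lifts to $\mathcal G$. By Proposition 3.1, $t(s)\not\equiv0$. After changing $s$ and translating $x,y$, we may assume
$$t=s^k,\qquad \xi=\eta=0.$$

Put $O=\mathbb C\{s,x,y\}$. Let $R$ be the local ring at the origin of the quotient of $O[z]$ by the equations (1). The map $R\to\mathcal O_{\mathcal V,0}$ is an isomorphism on completions, so it is faithfully flat. Hence $R$ is a normal domain, and (1) shows that its fraction field is that of $O$.

Identify $\omega_{\mathcal V}$ with the relative canonical sheaf using $ds$. Its reflexive powers are extended from $R$, because the module of differentials is, and reflexive hulls commute with flat extension. Set
$$F=\prod_{i=1}^9(y-f_i),\qquad\theta=\frac{(dx\wedge dy)^{\otimes2}}{F},\qquad M_m=\{\phi\in\operatorname{Frac}O:\ \phi\,\theta^m\in\omega_R^{[2m]}\}.$$
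It suffices to show that $\bigoplus_mM_m$ is not a finitely generated $R$-algebra.

Let $\nu$ be the monomial valuation with $\nu(s)=1/k$ and $\nu(x)=\nu(y)=1$. The *initial form* of $\phi\neq0$ is
$$\bar\phi=\big(s^{-k\nu(\phi)}\phi(s,s^ku,s^kv)\big)\big|_{s=0}\in\mathbb C(u,v).$$
For $\psi\in O$ it is a polynomial of degree at most $\nu(\psi)$.

By (2), $\nu(y-f_i)=1$, and the initial form of $y-f_i$ is an equation $\ell_i$ of the line through $B_i$. By (3), $\nu(g_i)\ge3$, so $\nu(z_i)\ge2$. Therefore $\nu\ge0$ on $R$ and $\nu>0$ on $\mathfrak m_R$. Let $\Pi(u,v)$ be the cubic equation of the triangle.

**Lemma 5.2.** *If $0\ne\phi\in M_m$, then $\nu(\phi)\ge3m$. If equality holds, then $\bar\phi\in\mathbb C\,\Pi^m$.*

*Proof.* Where all $y-f_i$ are nonzero, $s,x,y$ are coordinates on $\mathcal V$ and $\theta$ is a generator. Units of $R$ have value zero and constant initial form. After multiplying by one, we may therefore write
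$$\phi=\psi\Big/\prod_{i=1}^{14}(y-f_i)^e,\qquad\psi\in O.$$

Fix $p\in\Sigma$, a block $B_i$ containing $p$, and a small $s\ne0$. Blow up the plane at $(x_p,y_p)$, and consider the point of the exceptional curve given by the vertical direction. All $z_j$ are regular there. The value of $z_j$ is $0$ if $p\in B_j$, and is $h_{ij}(x_p)$ otherwise. These values tend to $0$ with $s$.

So a neighbourhood of this point maps to the smooth fibre $\mathcal V_s$ near the origin, and $\phi\theta^m$ pulls back to a holomorphic form. Along the exceptional curve, $\theta$ has order $2-3=-1$. Hence $\phi$ has order at least $m$ along it.

Thus $\psi$ has multiplicity at least $m+e\cdot\#\{j:p\in B_j\}$ at $(x_p,y_p)$. By semicontinuity, the same bound holds for $\bar\psi$ at $p$. So $\bar\phi=\bar\psi/\prod\ell_j^e$ has order at least $m$ along each exceptional curve of $S$. Its pole order along the line at infinity is at most $\nu(\phi)$.

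If $\nu(\phi)\le3m$, Lemma 5.1 shows that $\bar\phi/\Pi^m$ is constant. Then $\bar\phi$ has degree $3m$, which forces $\nu(\phi)=3m$. ∎

**Lemma 5.3.** *The module $M_m$ contains a $\mathbb C$-subspace $N_m$ of dimension $3m+3$ all of whose nonzero elements have value $3m+1$.*

*Proof.* Over $\mathcal G\setminus\{t=0\}$, let $\mathcal I$ be the ideal of the nine marked points in the plane. We claim that $\mathcal I\theta$ consists of holomorphic forms on the locus where $\mathcal X\to\mathcal G\setminus\{t=0\}$ is smooth.

Over good points this follows from the description of the fibres in §3. The form $\theta$ has order $-1$ along the exceptional curves over marked points. It has nonnegative order along the other exceptional curves, since at most two of the curves $y=f_i$ pass through an unmarked point.

Any polar divisor must therefore lie in $\{F=0\}$ and over the non-good locus. This set has codimension at least two, because $F$ vanishes on no component of a fibre. The claim follows.

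Now suppose $\psi\in O$ has multiplicity at least $m$ at every marked point for all small $s\neq0$. By the claim, $\psi\theta^m$ has no poles where $s\ne0$. It has no pole along $X$ because $F|_X\neq0$. So $\psi\in M_m$.

Consider the polynomials $P\in\mathbb C\{s\}[u,v]$ of degree at most $3m+1$ with multiplicity at least $m$ at each $(u_p(s),v_p(s))$. They form the kernel of a map of free $\mathbb C\{s\}$-modules. This kernel is a direct summand of rank at least
$$\binom{3m+3}{2}-9\binom{m+1}{2}=3m+3.$$
For such $P$, the function $t^{3m+1}P(s,x/t,y/t)$ lies in $M_m$. Its value is $3m+1$ whenever $P|_{s=0}\ne0$. Apply this to the $\mathbb C$-span of $3m+3$ basis elements. ∎

### Conclusion

Suppose $\bigoplus M_m$ is finitely generated. Choose $e\ge1$ with $M_{je}=M_e^j$ for all $j$. The two lemmas give
$$3je\le j\min\nu(M_e)\le3je+1,$$
so $\min\nu(M_e)=3e$. By the equality case of Lemma 5.2, we can choose generators $\phi_0,\dots,\phi_r$ of $M_e$ with
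$$\nu(\phi_0)=3e<\nu(\phi_i)\quad(i>0).$$

Let $R'=R[\phi_1/\phi_0,\dots,\phi_r/\phi_0]$. Let $\mathfrak n\subset R'$ be generated by $\mathfrak m_R$ and these ratios. Then $\nu\ge1/k$ on $\mathfrak n$, and $R'/\mathfrak n=\mathbb C$.

The subspace $N_{je}/\phi_0^j$ lies in $R'$, and its nonzero elements have value $1$. It therefore injects into the finite-dimensional space $R'/\mathfrak n^{k+1}$. Its dimension $3je+3$ is unbounded in $j$, a contradiction.

Finally, suppose a $\mathbb Q$-Gorenstein smoothing $\mathcal W$ of a P-modification blew down to $\mathcal V$. On general fibres the map would be an isomorphism, since a nontrivial modification between smooth surfaces contracts a $K$-negative curve. So $\mathcal W\to\mathcal V$ would be small with $K_{\mathcal W}$ relatively ample, and the canonical algebra would be finitely generated. This proves Theorem B. ∎

## 6. Proof of Theorem C

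All functors are on Artin local $W$-algebras with residue field $k$. A smooth morphism of deformation functors preserves the type of the hull. A morphism is smooth if it is surjective on tangent spaces and injective on obstruction spaces.

The singularity will be the cone over a curve embedded by a theta characteristic.

### Step 1. A rational fourfold

Choose a $k$-point of an incidence scheme with the type of $(Y,y)$. Blow up its points to obtain a surface $S$. The strict transforms $L_j$ of its lines are disjoint. By [V, §3], $\operatorname{Def}(S,\bigsqcup L_j)$ has the same type.

Fix $q\in\mathbb P^2$ and put
$$M_0=S\times\mathbb P^2,\qquad Z=\bigsqcup_j L_j\times\{q\},\qquad \pi:M=\operatorname{Bl}_ZM_0\to M_0 .$$

We have $H^i(\mathcal T_{M_0})=H^i(\mathcal T_S)$ for $i=1,2$, so $\operatorname{Def}(S)\to\operatorname{Def}(M_0)$ is smooth. Any deformation of $L_j\times\{q\}$ in $S_A\times\mathbb P^2_A$ projects to an $A$-point of $\mathbb P^2$, since its global functions are constant. Thus deformations of $(S,\bigsqcup L_j)$, together with one deformation of $q$ for each $j$, map smoothly to $\operatorname{Def}(M_0,Z)$.

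Moreover, $R\pi_*\mathcal T_M=\ker(\mathcal T_{M_0}\to N_{Z/M_0})$. So blowing up gives a map $\operatorname{Def}(M_0,Z)\to\operatorname{Def}(M)$ that is bijective on tangent and obstruction spaces (compare [LS]).

Hence $\operatorname{Def}(M)$ has the required type. Since $H^i(\mathcal O_M)=0$ for $i>0$, line bundles extend uniquely to every deformation of $M$.

### Step 2. A half-canonical curve

Let $H$ be very ample on $M$ and take $e\gg0$. Put
$$\mathcal L=\mathcal O(6eH),\qquad\mathcal E=\mathcal O(3eH-K_M)\oplus\mathcal O(4eH)\oplus\mathcal O(5eH).$$
A general section of $\mathcal E$ vanishes on a smooth connected curve $C$, with ideal sheaf $I\subset\mathcal O_M$. For $L=\mathcal L|_C$, adjunction gives $\omega_C=L^2$.

Put $E=H^0(M,\mathcal L)$. Let $N_M$ be the normal bundle of the embedding $M\subset\mathbb P$ given by $E$. Write $P^1$ for first-order principal parts. We use three standard facts.

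1. Fix finitely many vector bundles $\mathcal F$. For $e\gg0$ and all integers $b\neq0$, the group $H^i(\mathcal F(beH))$ vanishes for $i>0$ if $b>0$, and for $i<4$ if $b<0$.
2. By the Koszul complex, $H^1(I\otimes\mathcal F)=0$ if $H^i(\mathcal F\otimes\wedge^i\mathcal E^*)=0$ for $i=1,2,3$.
3. For $e\gg0$ and all $r\ge1$, the map
$$E\otimes H^0(\mathcal L^r)\longrightarrow H^0(P^1_M(\mathcal L)\otimes\mathcal L^r)\tag{4}$$
is surjective. This follows from bigraded Serre vanishing for the square of the ideal of the diagonal in $M\times M$.

We claim that
$$H^1(I\otimes\mathcal L)=H^1(I\otimes\mathcal E)=H^1(I\otimes N_M)=0.\tag{5}$$

The nonempty subsets of $\{3,4,5\}$ have sums $3,4,5,7,8,9,12$. So for $1\le i\le3$, each summand of $\mathcal L\otimes\wedge^i\mathcal E^*$ or $\mathcal E\otimes\wedge^i\mathcal E^*$ is either $\mathcal O_M$ or is covered by fact 1. This proves the first two vanishings.

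For the third, use
$$0\to\mathcal A\to E^*\otimes\mathcal L\to N_M\to0,\qquad\mathcal A=P^1_M(\mathcal L)^*\otimes\mathcal L.$$
The bundle $\mathcal A$ is an extension of $\mathcal T_M$ by $\mathcal O_M$. So fact 1 gives $H^i(N_M\otimes\wedge^i\mathcal E^*)=0$ for $i=1,2$. Since $\wedge^3\mathcal E^*=\omega_M\otimes\mathcal L^{-2}$, the group for $i=3$ is
$$\ker\big(H^4(P^1_M(\mathcal L)^*\otimes\omega_M\otimes\mathcal L^{-1})\to E^*\otimes H^4(\omega_M\otimes\mathcal L^{-1})\big).$$
It is dual to the cokernel of (4) for $r=1$, so it vanishes. This proves (5).

### Step 3. Graded deformations of the cone

Put $R=\bigoplus_{j\ge0}H^0(C,L^j)$ and $X=\operatorname{Spec}R$. This is a normal surface, smooth away from the vertex. It is Gorenstein because $\omega_R=R(2)$.

Let $\mathrm{Fl}$ be the functor of flat deformations $C_A\subset M_A\subset\mathbb P_A$. Let $\operatorname{Def}^{\rm gr}(R)$ be the functor of graded deformations of $R$. We show that there are smooth maps
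$$\operatorname{Def}(M)\leftarrow\mathrm{Hilb}_M\leftarrow\mathrm{Fl}\to\mathrm{Hilb}_C\to\operatorname{Def}^{\rm gr}(R).$$

*The first map* is smooth because $\mathcal L$ and its sections extend to every deformation.

*The second map.* Since $H^1(I\otimes\mathcal E)=0$, the section defining $C$ lifts to a section of $\mathcal E_A$ vanishing on $C_A$. By Nakayama's lemma it defines $C_A$. It extends to any further deformation of $M_A$ because $H^1(\mathcal E)=0$. This proves smoothness. Adjunction and uniqueness of extensions of line bundles also give $\omega_{C_A/A}\cong\mathcal O_{C_A}(2)$.

*The third map.* Let $A'\to A$ be a small extension with kernel $J$, and suppose $C_{A'}$ is given. Lifts of $M_A$ containing $C_{A'}$ exist locally: lift its local equations inside the ideal of $C_{A'}$. They form a torsor under $I\otimes N_M\otimes J$. By (5), a global lift exists. In particular, every $C_A$ comes from a flag.

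*The fourth map* sends $C_A$ to $\bigoplus_j H^0(C_A,\mathcal O(j))$. This is a flat deformation of $R$ because all sections of $L^j$ lift. For $j=1$ this follows from (5). For $j=2$ it follows from $\mathcal O(2)\cong\omega_{C_A/A}$. For $j\ge3$ it follows from $H^1(L^j)=0$.

Given a further graded deformation $R_{A'}$, lift the homogeneous coordinates of $\mathbb P$ to its degree-one part. They embed $\operatorname{Proj}R_{A'}$ as a lift of $C_A$. The map from $R_{A'}$ to the section ring of this lift is a map of flat deformations of $R$, and hence an isomorphism. So the fourth map is smooth.

Therefore $\operatorname{Def}^{\rm gr}(R)$ has the required type.

### Step 4. The other weights

Let $T^1$ and $T^2$ be the graded tangent and obstruction spaces of $X$.

**Lemma 6.1.** *We have $T^1_j=0$ for $j<0$ and $T^2_j=0$ for $j>0$.*

*Proof.* Embed $X$ in affine space by minimal homogeneous generators, of degrees $w_a\ge1$. Those of degree one form a basis of $H^0(L)$. The normal sequence of the punctured cone descends to
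$$0\to P^1_C(L)^*\otimes L\to\bigoplus_aL^{w_a}\to\mathcal N\to0 .$$
Since $R$ is normal, the standard description of $T^1$ and $T^2$ on the punctured cone [S, P] applies. It says that $T^1_j$ is the kernel of
$$H^1(P^1_C(L)^*\otimes L^{1+j})\to\bigoplus_aH^1(L^{w_a+j}),$$
and that $T^2_j$ embeds in the cokernel $H^1(\mathcal N\otimes L^j)$.

The Serre dual of this map is
$$\mu_j:\bigoplus_aH^0(L^{2-j-w_a})\to H^0(P^1_C(L)\otimes L^{1-j}).$$
For $j\ge2$ its source is zero. For $j=1$ it is the injective jet map $H^0(L)\to H^0(P^1_C(L))$. Hence $T^2_j=0$ for $j>0$.

For $j<0$ put $r=1-j\ge2$. The image of $\mu_j$ contains the image of the composite
$$E\otimes H^0(\mathcal L^r)\to H^0(P^1_M(\mathcal L)\otimes\mathcal L^r)\to H^0(P^1_M(\mathcal L)|_C\otimes L^r)\to H^0(P^1_C(L)\otimes L^r).$$
All three arrows are surjective:

* The first is (4).
* For the second, $P^1_M(\mathcal L)\otimes\mathcal L^r$ is an extension of $\mathcal L^{r+1}$ by $\Omega_M\otimes\mathcal L^{r+1}$. Facts 1 and 2 apply because $6(r+1)>12$.
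* The third comes from a surjection of bundles with kernel $\mathcal E^*|_C\otimes L^{r+1}$. Each summand of this kernel has degree greater than $2\deg L=\deg\omega_C$, so its $H^1$ vanishes.

Thus $\mu_j$ is surjective and $T^1_j=0$. ∎

### Step 5. The full deformation ring

Let $H_0=W[[\sigma]]/J_0$ be the hull of $\operatorname{Def}^{\rm gr}(R)$, with variables $\sigma$ dual to a basis of $T^1_0$. Put $H_1=H_0[[\tau]]$, with variables $\tau$ dual to a homogeneous basis of $T^1_{>0}$. Give $\sigma$ degree zero, and give a variable dual to $T^1_j$ degree $-j$. We show that $H_1$ is the hull of $\operatorname{Def}(X)$.

Start with the graded family over $H_0$ and the tautological first-order family in $\tau$. Extend them order by order to a family over $H_1$ that respects the total grading and restricts to the given family at $\tau=0$.

At each stage we must lift across a graded small extension whose kernel $K$ is spanned by multiples of the $\tau$. So $K$ lies in negative degrees. The obstruction lies in $(T^2\otimes K)_0$, which is zero by Lemma 6.1. The extension therefore exists. Its Kodaira–Spencer map is bijective because $T^1_{<0}=0$.

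Write $H_1=W[[\sigma,\tau]]/J_1$, where $J_1$ is generated by $J_0$. A formal family with bijective Kodaira–Spencer map is versal exactly when its obstruction map
$$(J_1/\mathfrak mJ_1)^*\to T^2$$
is injective. Here $\mathfrak m$ denotes the maximal ideal of the relevant power series ring.

Setting $\tau=0$ identifies $J_1/\mathfrak mJ_1$ with $J_0/\mathfrak mJ_0$. It identifies the obstruction map with the graded obstruction map
$$(J_0/\mathfrak mJ_0)^*\to T^2_0\subset T^2 .$$
The latter is injective because $H_0$ is a hull.

So $H_0[[\tau]]$ is the versal deformation ring of $X$, or equivalently of its vertex. By Step 3 it has the type of $(Y,y)$. This proves Theorem C. ∎

## References

[BC] K. Behnke, J. A. Christophersen, *M-resolutions and deformations of quotient singularities*, Amer. J. Math. 116 (1994).

[FP] B. Fantechi, R. Pardini, *On the Hilbert scheme of curves in higher-dimensional projective space*, Manuscripta Math. 90 (1996).

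[JS1] T. de Jong, D. van Straten, *On the base space of a semi-universal deformation of rational quadruple points*, Ann. of Math. 134 (1991).

[JS2] T. de Jong, D. van Straten, *On the deformation theory of rational surface singularities with reduced fundamental cycle*, J. Algebraic Geom. 3 (1994).

[JS3] T. de Jong, D. van Straten, *Deformation theory of sandwiched singularities*, Duke Math. J. 95 (1998).

[K] J. Kollár, *Flips, flops, minimal models, etc.*, Surveys in Differential Geometry 1 (1991).

[KSB] J. Kollár, N. Shepherd-Barron, *Threefolds and deformations of surface singularities*, Invent. Math. 91 (1988).

[LS] C. Liedtke, M. Satriano, *On the birational nature of lifting*, arXiv:1202.2942.

[LV] S. H. Lee, R. Vakil, *Mnëv–Sturmfels universality for schemes*, arXiv:1202.3934.

[P] H. Pinkham, *Deformations of algebraic varieties with $\mathbb G_m$ action*, Astérisque 20 (1974).

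[PS1] H. Park, D. Shin, *Deformations of sandwiched surface singularities and the minimal model program*, arXiv:2205.11165.

[PS2] H. Park, D. Shin, *Smoothing components of normal surface singularities and Kollár's conjecture*, arXiv:2612.16025.

[S] M. Schlessinger, *On rigid singularities*, Rice Univ. Studies 59 (1973).

[TU] J. Tevelev, G. Urzúa, *Categorical aspects of the Kollár–Shepherd-Barron correspondence*, arXiv:2204.13225.

[V] R. Vakil, *Murphy's law in algebraic geometry: badly-behaved deformation spaces*, Invent. Math. 164 (2006); arXiv:math/0411469.

[W] J. Wahl, *The Jacobian algebra of a graded Gorenstein singularity*, Duke Math. J. 55 (1987).

[Z] O. Zariski, *The theorem of Riemann–Roch for high multiples of an effective divisor on an algebraic surface*, Ann. of Math. 76 (1962).
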